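# Finite-time density blow-up for the Vaigant–Kazhikhov equations with no-slip boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-dimensional compressible Navier–Stokes equations with constant shear viscosity and bulk viscosity $\rho^\beta$ have global strong solutions for arbitrarily large data with vacuum on the torus and the plane ($\beta\ge1$), and under slip boundary conditions ($\beta>1$). The corresponding Dirichlet problem has remained open. We show that the theorem is false there. For every $\beta\ge1$ and every adiabatic exponent, in the disc or any other smooth bounded domain with an axis of symmetry, we construct strong solutions whose density becomes unbounded in finite time at a boundary point. There is no external force, and the initial energy can be arbitrarily small.

## 1. Introduction

In a smooth bounded domain $\Omega\subset\mathbb R^2$ consider

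$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)=\mu\Delta u+\nabla\big((\mu+\lambda)\operatorname{div}u\big)-\nabla P,\\
u|_{\partial\Omega}=0,
\end{cases}
\qquad \lambda=\rho^\beta,\quad P=\rho^\gamma. \tag{1.1}
$$

Rescaling $\rho,t,x$ reduces any $\mu>0$ to $\mu=1$ and only dilates $\Omega$. We take $\mu=1$.

### Previous results

Vaigant and Kazhikhov [1] introduced this model. With periodic or slip conditions on a rectangle, they proved global regularity for large data with positive density when $\beta>3$. Jiu, Wang and Xin [2] allowed vacuum on the torus. In their Remark 1.4 they asked for a similar theory for the Cauchy problem and for the Dirichlet problem.

Apart from the Dirichlet problem, that theory now exists.

- Huang and Li [3, 4] treated $\beta>4/3$ on $\mathbb T^2$ and $\mathbb R^2$. Fan, Li and Li [5] did so under Navier slip conditions.
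- Fan, Jiang, Li and Lü [6, 7] reached $\beta>1$ in all three settings.
- Fan, Huang and Lei [8] and Li, Liang and Ye [9] reached $\beta=1$ on $\mathbb T^2$ and $\mathbb R^2$, respectively.

On the torus and in bounded domains, the results of [7, 8] have the following form. *For any $q>2$, all data $0\le\rho_0\in W^{1,q}$, $u_0\in H^1$ of positive mass generate a unique global strong solution. On $[0,T]$ its density is bounded in terms of $T$, the mass, $\|\rho_0\|_\infty$ and $\|u_0\|_{H^1}$.*

Under the no-slip condition, large-data global strong solutions are known, to my knowledge, only for rotationally symmetric flows in a disc. This is due to Huang, Su, Yan and Yu [10] for $\beta>1$, and to Huang and Meng [11] for $\beta\ge1$ with swirl.

### The new results

For $q>2$, a *strong solution* on $[0,T]$ is a solution of (1.1) with

$$
\begin{gathered}
0\le\rho\in C([0,T];W^{1,q}),\qquad u\in L^\infty_tH^1_0\cap L^2_tH^2\cap L^1_tW^{2,q},\\
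\sqrt\rho\,u_t\in L^2_tL^2,\qquad \rho u\in C([0,T];L^2),
\end{gathered}
$$

which takes the initial values $(\rho_0,\rho_0u_0)$. Apart from the boundary condition, this class contains those of [7, 8].

**Theorem 1.** *Let $\Omega$ be a bounded $C^\infty$ domain that is symmetric about a line, and let $x_*\in\partial\Omega$ lie on that line. Let $\beta\ge1$ and $\gamma\ge1$. There is $q>2$ such that, for every $\eta>0$, there are initial data with the following properties.*

1. *$\rho_0\in W^{1,q}$ and $u_0\in W^{2,q}\cap H_0^1$. Both are $C^\infty$ on $\overline\Omega\setminus\{x_*\}$. They satisfy $0\le\rho_0\le1$, $\|\rho_0\|_{L^1}+\|u_0\|_{H^1}\le\eta$, and the compatibility condition*
$$\Delta u_0+\nabla\big((1+\rho_0^\beta)\operatorname{div}u_0\big)-\nabla\rho_0^\gamma=0. \tag{1.2}$$
2. *There is $T^*\in(0,\eta)$ such that (1.1) has a unique strong solution on $[0,T]$ for each $T<T^*$, and*
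$$\lim_{t\uparrow T^*}\|\rho(t)\|_{L^\infty}=\infty .$$
3. *On $[0,T^*)$ one has $\rho(t,x)^\beta\le C\log(e+|x-x_*|^{-1})$ and $\|u(t)\|_{W^{1,10}}\le C$.*

Thus no choice of $\beta\geq1$, however large, extends the global strong-solution theorem to no-slip walls. The a priori density bound behind that theorem fails even for smooth data without vacuum.

**Corollary 2.** *In the setting of Theorem 1, there are data $(\rho_0^n,u_0^n)\in C^\infty(\overline\Omega)$ of a fixed mass, bounded in $W^{1,q}\times W^{2,q}$, which satisfy (1.2) and $0<\rho_0^n\le2$ on $\overline\Omega$. Their strong solutions exist up to times $t_n<\eta$, and $\|\rho^n(t_n)\|_\infty\to\infty$.*

The exponent $q$ that we obtain is close to $2$, and the data in Theorem 1 contain vacuum. Both features are allowed in the global theorems quoted above. We do not decide whether a single datum in the smoother class $\rho_0\in W^{2,q}$ of [2] can blow up.

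### The mechanism

On the torus, the effective viscous flux is determined up to a constant by the inertial term. At a no-slip wall it contains an additional harmonic term, and we show that this term has a sign in a cone about the normal.

Dense fluid has a large bulk viscosity and resists compression. Because of the sign, a dense region in the cone multiplies the compression rate at all points closer to $x_*$ by a factor greater than one. A chain of such regions at geometrically decreasing scales therefore gives unbounded amplification.

We hide such a chain in $W^{1,q}$ data. Its $j$-th member starts as a thin needle of low density. It becomes effective only after a vertical compression by a factor $e^{\sigma_j}$, where $\sigma_j$ grows slowly and linearly in $j$. Each effective needle passes on more additional compression than the next one needs.

Our splitting of the velocity into a main term and a remainder follows the idea of Kiselev and Šverák [12]. The use of Hölder data that vary slowly across scales is inspired by Elgindi [13], and the use of separated bumps by Córdoba, Martínez-Zoroa and Zheng [14]. Those papers concern incompressible Euler flows. The function $\theta$ below comes from [1], the estimates of the acceleration follow Hoff [15], and the Lagrangian uniqueness argument is in the spirit of [16].

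We use the standard $W^{1,p}$, $W^{2,p}$ and Schauder estimates, global and local, for the Dirichlet problem for strongly elliptic systems [17]. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, and

$$L=\Delta+\nabla\operatorname{div},\qquad D_t=\partial_t+u\cdot\nabla,\qquad v=D_tu .$$

The inverse $L^{-1}$ is taken with zero boundary values.

## 2. Local theory

Let $X(t,a)$ be the flow of $u$. Put $M=\nabla X$, $J=\det M$, $U=u\circ X$ and $V=U_t=v\circ X$. Then $\rho\circ X=\rho_0/J$, and the momentum equation becomes

$$\rho_0U_t=\operatorname{div}(\mathcal A\nabla U-\mathcal P). \tag{2.1}$$

Here, with $\lambda$ and $P$ evaluated at $\rho_0/J$,

$$
\mathcal A\xi:\zeta=J\big[\xi M^{-1}:\zeta M^{-1}+(1+\lambda)\operatorname{tr}(\xi M^{-1})\operatorname{tr}(\zeta M^{-1})\big],\qquad
\mathcal P:\zeta=JP\operatorname{tr}(\zeta M^{-1}).
$$

Differentiating in time gives

$$\partial_t(\rho_0V)=\operatorname{div}(\mathcal A\nabla V+\mathcal G),\qquad \mathcal G=\mathcal A_t\nabla U-\mathcal P_t. \tag{2.2}$$

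**Lemma 3.** *Let $0\le\rho_0\in L^\infty$, $v_0\in H_0^1$ and $\mathcal G\in W^{1,\infty}_tL^2$. Let $\mathcal A\in W^{1,\infty}_tL^\infty$ be symmetric and uniformly positive definite. Then the linear equation in (2.2) has a unique solution $V\in L^\infty_tH_0^1$ with $\sqrt{\rho_0}V\in H^1_tL^2$ and $\sqrt{\rho_0}V(0)=\sqrt{\rho_0}v_0$. For a.e. $t$,*

$$
\mathcal E(t)+\int_0^t\|\partial_t(\sqrt{\rho_0}V)\|_2^2\le\mathcal E_0+\int_0^t\!\!\int\Big(\tfrac12\mathcal A_t\nabla V:\nabla V+\mathcal G_t:\nabla V\Big). \tag{2.3}
$$

*Here $\mathcal E=\int(\frac12\mathcal A\nabla V+\mathcal G):\nabla V$, and $\mathcal E_0$ is this expression at $t=0$ with $V=v_0$.*

*Proof.* Uniqueness follows by testing with $V$. For existence, replace $\rho_0$ by $\rho_0+\kappa$ and use Galerkin's method, testing with $V_t$. This gives (2.3) for the solutions $V^\kappa$. By Gronwall's inequality, $V^\kappa$ is bounded in $L^\infty_tH^1$ and $\sqrt{\rho_0+\kappa}\,V_t^\kappa$ is bounded in $L^2_tL^2$. A weak limit $V$ solves the problem. Since $\kappa V_t^\kappa\to0$ in $L^2_tL^2$, testing the difference equation with $V^\kappa-V$ gives strong convergence in $L^2_tH^1$. So (2.3) passes to the limit. ∎

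Fix $q>2$. Call $(\rho_0,u_0)$ *admissible* if $0\le\rho_0\in W^{1,q}$, $u_0\in H_0^1$, and the left side of (1.2) equals $\rho_0v_0$ for some $v_0\in H_0^1$. Then $u_0\in W^{2,q}$ by elliptic regularity. Call a strong solution *regular* if

$$U\in L^\infty_tW^{2,q},\qquad V\in L^\infty_tH_0^1,\qquad \sqrt{\rho_0}V\in H^1_tL^2,\qquad U(0)=u_0.$$

**Proposition 4.** *Let the data be admissible.*

*(a) There is a regular solution on some interval $[0,T]$. The time $T$ and the norms of the solution are controlled by $\|\rho_0\|_{W^{1,q}}+\|v_0\|_{H^1}$.*

*(b) Every strong solution with these data agrees with the regular solution while both exist. If the maximal regular solution has lifespan $T^*<\infty$, then $\|\rho\|_{W^{1,q}}+\|v\|_{H^1}$ is not essentially bounded on $(0,T^*)$.*

*(c) Let $t_0<T^*$. Take admissible data with the same $v_0$ and with $\rho_0^n\to\rho_0$ in $W^{1,q}$. For large $n$ their regular solutions exist on $[0,t_0]$, and $\rho^n\to\rho$ uniformly there.*

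*Proof.* (a) Consider the set of $\bar U$ with

$$\bar U(0)=u_0,\qquad \|\bar U\|_{L^\infty_tW^{2,q}}+\|\bar U_t\|_{L^\infty_tH_0^1}\le K.$$

It is convex and compact in $C([0,T];C^1(\overline\Omega))$. Form $M=I+\int_0^t\nabla\bar U$ and $\mathcal A,\mathcal P,\mathcal G$ from $\bar U$. Let $C_0$ denote constants independent of $K$.

For $T$ small depending on $K$, the difference $M-I$ is small in $W^{1,q}$. By interpolation, $\bar U-u_0$ is small in $C^1$. Since $\beta,\gamma\ge1$, it follows that

$$\mathcal A\ge\tfrac12,\qquad\|(\mathcal A,\mathcal P)\|_{W^{1,q}}+\|(\mathcal A_t,\mathcal G)\|_\infty\le C_0,\qquad\|\mathcal G_t\|_2\le C(K).$$

After decreasing $T$, Lemma 3 gives $V$ with $\|V\|_{H^1}\le C_0$. Define $U(t)\in H_0^1$ by $\operatorname{div}(\mathcal A\nabla U-\mathcal P)=\rho_0V$. Then $U(0)=u_0$ and $\|U\|_{W^{2,q}}\le C_0$. Differentiation in time gives

$$\operatorname{div}\big(\mathcal A\nabla(U_t-V)\big)=\operatorname{div}\big(\mathcal A_t\nabla(\bar U-U)\big),$$

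so $\|U_t\|_{H^1}\le C_0$.

For large $K$, the map $\bar U\mapsto U$ therefore preserves the set. It is continuous by compactness and uniqueness for the two linear problems. At a Schauder fixed point the last identity gives $U_t=V$, and hence (2.1). The map $X=a+\int_0^tU$ is $C^1$-close to the identity and fixes $\partial\Omega$. It is thus a diffeomorphism, and we can return to Eulerian variables.

(b) Let $U'$ come from another strong solution and put $d=U'-U$. The matrices $M'$ and $M'^{-1}$ are bounded because $\nabla u'\in L^1_tL^\infty$. We have

$$\partial_t(\rho_0d)=\operatorname{div}\big(\mathcal A'\nabla d+(\mathcal A'-\mathcal A)\nabla U-\mathcal P'+\mathcal P\big),\qquad|\mathcal A'-\mathcal A|+|\mathcal P'-\mathcal P|\le C\int_0^t|\nabla d|.$$

Testing with $d$ gives $\int_0^t\|\nabla d\|_2^2\le C\int_0^t\int_0^s\|\nabla d\|_2^2$, so $d=0$. The continuation statement follows from (a), since the solution is admissible at almost every time.

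(c) Suppose that, for large $n$, the solutions exist on $[0,t]\subset[0,t_0]$ with bounded norms. By compactness and (b), $U^n\to U$ in $C([0,t];C^{1,\alpha})$ for $0<\alpha<1-2/q$. Then (2.3) and Gronwall's inequality bound $\|V^n\|_{H^1}$. The elliptic estimate $\|U^n\|_{W^{2,q}}\le C(1+\|\nabla M^n\|_q)$, together with $M^n_t=\nabla U^n$, bounds $\|\rho^n\|_{W^{1,q}}$. For large $n$ these bounds depend only on the limiting solution on $[0,t_0]$, and not on $t$. By (a), we can increase $t$ by a fixed amount until it reaches $t_0$. ∎

## 3. The effective viscous flux at a no-slip wall

Choose coordinates so that $x_*=0$, the symmetry is $x_1\mapsto-x_1$, and the inner normal at $0$ is $(0,1)$. For scalar $g$ define

$$\mathcal Tg=L^{-1}\nabla g,\qquad\mathcal Kg=\tfrac12g-\operatorname{div}\mathcal Tg .$$

The operator $\mathcal K$ is bounded on $L^p$ and on $W^{1,p}$ for $1<p<\infty$. Taking the divergence of $L\mathcal Tg=\nabla g$ shows that $\mathcal Kg$ is harmonic. Also $\mathcal K$ is self-adjoint, because

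$$\int g'\operatorname{div}\mathcal Tg=\int\big(\nabla\mathcal Tg':\nabla\mathcal Tg+\operatorname{div}\mathcal Tg'\operatorname{div}\mathcal Tg\big).$$

The field $Z(x)=x/(4\pi|x|^2)$ solves $LZ=\nabla\delta$, where $\delta$ is the Dirac mass. Hence $\mathcal T$ has kernel $Z(x-y)+\Xi(x,y)$, where

$$L_x\Xi=0\ \text{ in }\Omega,\qquad\Xi(x,y)=-Z(x-y)\ \text{ for }x\in\partial\Omega.$$

The operator $\mathcal K$ has the symmetric kernel $k(x,y)=-\operatorname{div}_x\Xi(x,y)$.

**Lemma 5.** *Let $\Gamma=\{|x_1|\le x_2/2,\ |x|\le r_*\}$, with $r_*\in(0,1)$ sufficiently small. For $y\in\Gamma\setminus\{0\}$,*

$$|\nabla_x^m\Xi(x,y)|\le C|y|^{-1}(|x|+|y|)^{-m}\qquad(x\in\overline\Omega,\ m=1,2,3), \tag{3.1}$$

$$c\,(|x|+|y|)^{-2}\le k(x,y)\le C(|x|+|y|)^{-2}\qquad(x\in\Gamma). \tag{3.2}$$

*Proof.* Let $\tilde Z$ be $Z(\cdot-y)$, cut off so that it vanishes for $|x-y|\le|y|/8$ and is unchanged for $|x-y|\ge|y|/4$. With $d=|x|+|y|$ we have $|\nabla^m\tilde Z|\le C_md^{-1-m}$. The field $\Xi+\tilde Z$ vanishes on $\partial\Omega$ and solves $L(\Xi+\tilde Z)=L\tilde Z$. The energy estimate gives $\|\nabla(\Xi+\tilde Z)\|_2\le C/|y|$. Local interior and boundary estimates at scale $cd$ now give (3.1).

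By the symmetry of $k$, it suffices to prove (3.2) for $|x|\le|y|$. The upper bound then follows from (3.1).

For the lower bound, let $y_n\to0$ in $\Gamma$ with $y_n/|y_n|\to\zeta$, and consider the fields $|y_n|\,\Xi(|y_n|z,y_n)$. Their Dirichlet energies are bounded. By (3.1), after flattening the boundary, a subsequence converges locally in $C^2$ up to the boundary. The limit $\Xi_\infty$ has finite energy, solves $L\Xi_\infty=0$ in the upper half-plane, and equals $-Z(z-\zeta)$ on the real axis. Such a solution is unique, by the energy method.

In complex notation it is

$$\Xi_\infty=3\psi(z)-(z-\bar z)\overline{\psi'(z)},\qquad\psi(z)=-\frac1{12\pi(z-\bar\zeta)} .$$

Indeed, $\operatorname{div}\Xi_\infty=4\operatorname{Re}\psi'$ and $\Delta\Xi_\infty=-4\overline{\psi''}=-\nabla\operatorname{div}\Xi_\infty$. The boundary values are correct because $Z(z-\zeta)=1/(4\pi(\bar z-\bar\zeta))$. Therefore

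$$-\operatorname{div}\Xi_\infty(z)=\frac{(z_2+\zeta_2)^2-(z_1-\zeta_1)^2}{3\pi|z-\bar\zeta|^4}.$$

This is bounded below by a positive constant when $|z_1|\le z_2/2$, $|\zeta_1|\le\zeta_2/2$ and $|z|\le|\zeta|=1$. The lower bound follows for small $r_*$. ∎

For a regular solution put

$$Q=P-\lambda\operatorname{div}u,\qquad W=L^{-1}(\rho v),\qquad b(\rho)=\frac{\rho^\beta}{2+\rho^\beta},\qquad\theta(\rho)=2\log\rho+\frac{\rho^\beta}\beta .$$

Let $f=\frac12Q-\operatorname{div}u$, so that $-2f=(2+\lambda)\operatorname{div}u-P$ is the effective viscous flux. The momentum equation reads $Lu=\rho v+\nabla Q$. Hence

$$u=W+\mathcal TQ,\qquad f=\mathcal KQ-\operatorname{div}W,\qquad Q=(1-b)P+2bf. \tag{3.3}$$

Where $\rho>0$, the continuity equation gives

$$D_t\theta(\rho)=2f-P. \tag{3.4}$$

## 4. The initial data

The parameters are a small $\varepsilon>0$, numbers $0<h\le\frac12$ and $0<T\le\tau\le1$, an integer $N\ge1$, and a length $0<r\le r_*/5$. **From now on, $c$ and $C$ are independent of all these parameters and of $j$ and $t$.** They may depend on $\Omega,x_*,\beta,\gamma$.

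For $j\ge0$ set

$$y_j=16^{-j}r,\qquad\sigma_j=h\max(j-N,0),\qquad\delta_j=e^{-3\sigma_j/4}.$$

For $s\ge0$ define $R_j(s)$ by

$$\theta(R_j(s))=\theta(\delta_j)+2s,$$

and put

$$\alpha_j=\varepsilon R_j(\sigma_j)e^{-5\sigma_j/4},\qquad A_j(s)=\frac{\alpha_j\delta_je^{2s}}{R_j(s)},\qquad b_j=b(R_j),\qquad g_j=b_jA_j .$$

The functions $R_j(s)$ and $A_j(s)$ will describe the density and the relative area of the $j$-th needle after vertical compression by $e^s$. They satisfy

$$(\log R_j)'=1-b_j,\qquad(\log A_j)'=1+b_j,\qquad A_j(0)=\alpha_j,\qquad A_j(\sigma_j)=\varepsilon. \tag{4.1}$$

In particular, $\alpha_j\le\varepsilon$ and $(\log g_j)'\ge1$. Since $\theta(R_j(\sigma_j))=\sigma_j/2+\delta_j^\beta/\beta$, we have $R_j(\sigma_j)\ge c$. For $0\le s\le\sigma_j+2$ we also have

$$R_j(s)^\beta\le C(1+\sigma_j),\qquad A_j(s)\le C\varepsilon e^{s-\sigma_j}\le C\varepsilon. \tag{4.2}$$

Let

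$$\varphi(\xi)=\exp\Big(-\frac1{1-\xi_1^2}-\frac1{(\xi_2-1)(2-\xi_2)}\Big)$$

on $(-1,1)\times(1,2)$, and let $\varphi=0$ elsewhere. Define

$$\rho_0(a)=\sum_{j\ge0}\delta_j\,\varphi\Big(\frac{a_1}{\alpha_jy_j},\frac{a_2}{y_j}\Big). \tag{4.3}$$

Let $u_0\in H_0^1$ solve (1.2), so that $v_0=0$.

**Lemma 6.** *$\rho_0\in W^{1,q}$ for $q=2+h/30$.*

*Proof.* The summands have disjoint supports, and $\alpha_j\ge c\varepsilon e^{-5\sigma_j/4}$. The $j$-th summand contributes to $\|\nabla\rho_0\|_q^q$ at most

$$C\delta_j^q\alpha_j^{1-q}y_j^{2-q}\le C\varepsilon^{1-q}r^{2-q}\,16^{(q-2)j}e^{-(5-2q)\sigma_j/4}.$$

This is summable, because $(q-2)\log16<h/10<(5-2q)h/4$. ∎

We fix this $q$. The data are admissible. They are smooth away from $0$, because $\varphi^\beta$ and $\varphi^\gamma$ are smooth. Moreover

$$0\le\rho_0\le1,\qquad\|\rho_0\|_1\le Cr^2,\qquad\|u_0\|_{H^1}\le C\|\rho_0^\gamma\|_2\le Cr. \tag{4.4}$$

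Let $(\rho,u)$ be the maximal regular solution, defined on $[0,T^*)$. By uniqueness, $\rho$ and $u_2$ are even in $x_1$, and $u_1$ is odd.

The $j$-th *needle* is $B_j(t)=X(t,B_j(0))$, where

$$B_j(0)=(-\alpha_jy_j,\alpha_jy_j)\times(y_j,2y_j).$$

Its *core* is the image of the concentric rectangle with half the side lengths. Both $\rho$ and $Q$ vanish outside $B=\bigcup_jB_j$, and in particular on $\partial\Omega$. Define

$$m_j(t)=\int_{B_j\cap\Gamma}k(0,y)|Q|\,dy,\qquad\Lambda_j=\sum_{i\le j}m_i,\qquad S_j(t)=\int_0^t\Lambda_j,\qquad Y_j=y_je^{-S_j}.$$

The strain $S_j$ is nondecreasing in $t$ and in $j$, so $Y_{j+1}\le Y_j/16$. The function $Q$ is Hölder continuous in $x$ and vanishes at $0$. Thus $\sum_jm_j$ is bounded on compact subintervals of $[0,T^*)$.

When no argument is shown, $R_j,A_j,b_j,g_j$ are evaluated at $s=S_j(t)$.

## 5. The main estimates

Consider the following conditions, required for all $j\geq0$.

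- **(H1)** $S_j\le\sigma_j+2$.
- **(H2)** $B_j$ lies in the box $\mathcal B_j=\{|x_1|\le A_j^{1/2}Y_j,\ Y_j/2\le x_2\le4Y_j\}$.
- **(H3)** $|\theta(\rho(t,X(t,a)))-\theta(\rho_0(a))-2S_j|\le1$ for $a\in B_j(0)$.
- **(H4)** $\int_0^tR_j^\gamma\le\tau$.
- **(H5)** $\|W\|_{C^1}\le\varepsilon^2$.

**Proposition 7.** *One can choose $\tau,\varepsilon,h,T$, independently of $N$ and $r$, so that (H1)–(H5) hold on $[0,\min(T,T^*))$. All the estimates in the proof then hold on that interval.*

*Proof.* The conditions hold at $t=0$. Assume that they hold on $[0,t_1]$, where $t_1<\min(T,T^*)$. We improve each of them.

The parameters are chosen in the following order. First $\tau$ is small, and then $\varepsilon$ is small. Next $h=c_1\varepsilon/2$, where $c_1$ is the parameter-independent constant in Step 5. Finally $T$ is small in terms of $\tau$ and $\varepsilon$. By (4.2), all the boxes lie in $\Gamma$.

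### Step 1. Density and area of the needles

On $B_j$, (H3) gives $\theta(\rho)\le\theta(R_j)+1$. Hence $\rho\le2R_j$ and $\rho^\beta\le R_j^\beta+\beta$. On the core, $\rho_0\ge c\delta_j$, so $\theta(\rho)\ge\theta(R_j)-C$ and $\rho\ge cR_j$. Thus

$$\rho\le2R_j,\quad b(\rho)\le Cb_j\quad\text{on }B_j;\qquad\rho\ge cR_j,\quad b(\rho)\ge cb_j\quad\text{on its core}. \tag{5.1}$$

The Jacobian $J=\rho_0/\rho$ satisfies, again by (H3),

$$2\log J\le-2S_j+R_j^\beta/\beta+2\le2\log(\delta_j/R_j)+3 .$$

On the core, $J\ge c\delta_j/R_j$. Since $|B_j(0)|\,\delta_j/R_j=2A_jY_j^2$, we obtain

$$|X(t,D)|\le CA_jY_j^2\frac{|D|}{|B_j(0)|}\quad\text{for }D\subset B_j(0),\qquad|\text{core of }B_j|\ge cA_jY_j^2. \tag{5.2}$$

On $B_j$ we have $|x|\le16^{-j}$, and $\sigma_j\le j$. So (4.2) gives

$$\rho(t,x)^\beta\le C\log(e+|x|^{-1}),\qquad\|\rho\|_p\le C_p\quad(p<\infty). \tag{5.3}$$

### Step 2. An elliptic estimate independent of $\sup\rho$

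The $Y_j/8$-neighbourhoods of the boxes $\mathcal B_j$ are disjoint and lie in $\Omega$. Also $|B_j|\le C\varepsilon Y_j^2$. By the mean value property, every harmonic function $\Phi$ satisfies

$$\|\Phi\|_{L^p(B)}\le(C\varepsilon)^{1/p}\|\Phi\|_p.$$

Apply this to $\mathcal Kg$ and to its gradient. For small $\varepsilon$ and $2\le p\le10$ we get

$$\|\mathcal Kg\|_{L^p(B)}\le\tfrac14\|g\|_p,\qquad\|\nabla\mathcal Kg\|_{L^p(B)}\le\tfrac14\|g\|_{W^{1,p}}. \tag{5.4}$$

Suppose that $z\in H_0^1$ solves $Lz+\nabla(\lambda\operatorname{div}z)=F\in W^{-1,p}$. Put $Q_z=-\lambda\operatorname{div}z$. Then $z=L^{-1}F+\mathcal TQ_z$, and taking the divergence gives

$$Q_z=2b\,\mathcal KQ_z-2b\operatorname{div}L^{-1}F .$$

Here $0\le b\le1$ and $b$ vanishes outside $B$. By (5.4), the operator $2b\mathcal K$ has norm at most $\frac12$ on both $L^2$ and $L^p$. The Neumann series yields

$$\|\nabla z\|_p\le C\|F\|_{W^{-1,p}}\qquad(2\le p\le10). \tag{5.5}$$

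### Step 3. Inertia is small: improvement of (H5)

We have $Lu+\nabla(\lambda\operatorname{div}u)=LW+\nabla P$. By (H5), (5.3) and (5.5),

$$\|\nabla u\|_{10}\le C. \tag{5.6}$$

Along trajectories,

$$
\begin{gathered}
J_t=J\operatorname{div}u,\qquad(M^{-1})_t=-M^{-1}\nabla u,\qquad D_t\nabla u=\nabla v-(\nabla u)^2,\\
D_t\lambda=-\beta\lambda\operatorname{div}u,\qquad D_tP=-\gamma P\operatorname{div}u.
\end{gathered}
$$

Put $\omega=1+\lambda+P$ and $\chi=1+|\nabla u|$. These identities give $|\mathcal A_t\nabla V:\nabla V|\le CJ\omega\chi|\nabla v|^2$. They also give $\mathcal G:\zeta=JG:\zeta M^{-1}$ and $\mathcal G_t:\zeta=JG':\zeta M^{-1}$, where

$$|G|\le C\omega\chi^2,\qquad|G'|\le C\omega(\chi|\nabla v|+\chi^3).$$

By (5.3) and (5.6), $\|\omega\chi^2\|_4+\|\omega\chi^3\|_2\le C$.

Let $\mathcal D=\|\partial_t(\sqrt{\rho_0}V)\|_2$. Since $v_0=0$, inequality (2.3) in Eulerian variables gives

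$$\tfrac14\|\nabla v(t)\|_2^2+\int_0^t\mathcal D^2\le C+C\int_0^t\|\nabla v\|_2\big(1+\|\nabla v\|_4\big).$$

Equation (2.2) reads

$$Lv+\nabla(\lambda\operatorname{div}v)=\sqrt\rho\,\xi-\operatorname{div}G,\qquad\|\xi\|_2=\mathcal D.$$

Since $L^{4/3}\subset W^{-1,4}$, estimates (5.3) and (5.5) give $\|\nabla v\|_4\le C(1+\mathcal D)$. Young's and Gronwall's inequalities now yield

$$\|v(t)\|_{H^1}^2+\int_0^t\mathcal D^2\le C. \tag{5.7}$$

In particular $\|\sqrt\rho\,v\|_2\le\int_0^t\mathcal D\le Ct^{1/2}$. Thus $\|\rho v\|_{4/3}\le Ct^{1/2}$, while $\|\rho v\|_4\le C$. By interpolation,

$$\|W\|_{C^1}\le C\|W\|_{W^{2,3}}\le C\|\rho v\|_3\le CT^{1/12}\le\tfrac12\varepsilon^2 \tag{5.8}$$

for small $T$.

For any regular solution, $\rho v=Lu-\nabla Q$ is continuous in $H^{-1}$ and locally bounded in $L^3$. So $W$ is continuous in time with values in $C^1$, and (5.8) holds at every time in $[0,t_1]$.

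### Step 4. Positivity and size of the flux

By (3.3), on $B$ we have

$$f=f_0+2\mathcal K(bf),\qquad f_0=\mathcal K\big((1-b)P\big)-\operatorname{div}W .$$

For $j\le N$ we have $1\le R_j\le C$ and $A_j\ge\varepsilon$. So $(1-b)P\ge c$ on the core of $B_j$. Using (3.2), the core of $B_0$ and (H5), we find $f_0\ge c\varepsilon-C\varepsilon^2>0$ on $B$.

On $L^2(B)$ the operator $f\mapsto2\mathcal K(bf)$ preserves positivity by (3.2), and has norm at most $\frac12$ by (5.4). Therefore $f>0$ on $B$, and $Q\ge(1-b)P\ge0$. In particular $m_j\ge c\varepsilon$ for $j\le N$, so

$$\Lambda_j\ge c\varepsilon\quad\text{for all }j,\qquad\Lambda_N\ge c\varepsilon N. \tag{5.9}$$

Let $x\in B_j$ and $y\in B_i$. If $i\le j$, then $k(x,y)$ is comparable to $k(0,y)$. If $i>j$, then $k(x,y)\le C4^{j-i}k(0,y)$. Hence, on $B_j$,

$$c\Lambda_j\le f\le C\Big(\Lambda_j+\sum_{i>j}4^{j-i}m_i\Big).$$

With (3.3), (5.1) and (5.2), this gives

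$$m_i\le C\varepsilon\Big(R_i^\gamma+\Lambda_i+\sum_{l>i}4^{i-l}m_l\Big).$$

Define

$$\tilde m_j=\sum_{i>j}2^{j-i}m_i,\qquad\Pi_j=1+\sum_{i\ge j}2^{j-i}R_i^\gamma .$$

By (H4), $\int_0^t\Pi_j\le3\tau$. Multiply the bound for $m_i$ by $2^{j-i}$ and sum over $i>j$. We have $\sum_{i>j}2^{j-i}\Lambda_i=\Lambda_j+2\tilde m_j$, and the double sum is at most $\tilde m_j$. Hence

$$\tilde m_j\le C\varepsilon(\Pi_j+\Lambda_j+3\tilde m_j).$$

Absorbing the last term, we conclude that on $B_j$

$$c\Lambda_j\le f\le C(\Lambda_j+\Pi_j),\qquad Q\le C\big(R_j^\gamma+b_j(\Lambda_j+\Pi_j)\big). \tag{5.10}$$

Integrating $k(0,y)Q$ over the core and over the whole needle gives

$$c\,g_j\Lambda_j\le m_j\le C(g_j\Lambda_j+A_j\Pi_j). \tag{5.11}$$

Since $S_j'=\Lambda_j$ and $(\log g_j)'\ge1$, it follows that

$$\int_0^tm_j\le Cg_j(S_j(t))+C_2\varepsilon\tau\le C\varepsilon, \tag{5.12}$$

where $C_2$ is independent of the parameters.

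### Step 5. The chain reaction: improvement of (H1)

We claim that

$$S_j\le\sigma_j+1\quad\text{for all }j. \tag{5.13}$$

Suppose that $S_j(t)>\sigma_j+1$. Then $S_{j+1}(t)\ge S_j(t)>\sigma_{j+1}+\frac12$. By (5.11) and $g_{j+1}(\sigma_{j+1})\ge c\varepsilon$,

$$S_{j+1}(t)-S_j(t)=\int_0^tm_{j+1}\ge c\int_{\sigma_{j+1}}^{\sigma_{j+1}+1/2}g_{j+1}(s)\,ds\ge c_1\varepsilon .$$

This defines $c_1$, and we take $h=c_1\varepsilon/2$. Then

$$S_{j+1}(t)-\sigma_{j+1}\ge S_j(t)-\sigma_j+h.$$

Iterating gives $S_i(t)-\sigma_i\to\infty$ as $i\to\infty$, contrary to (H1). This proves (5.13).

### Step 6. The pressure: improvement of (H4)

We first show that

$$R_j\ge1\quad\Longrightarrow\quad\Lambda_j\ge c\varepsilon e^{c\sigma_j}. \tag{5.14}$$

For $j\le N$ this is (5.9). Let $j>N$ and $R_j\ge1$. Then

$$2S_j=\theta(R_j)-\theta(\delta_j)\ge-2\log\delta_j=\tfrac32\sigma_j.$$

By (5.12) and $S_N\le1$,

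$$\tfrac34\sigma_j\le S_j\le1+C\sum_{N<i\le j}g_i+C_2\varepsilon\tau(j-N).$$

Choose $\tau$ so that $C_2\tau\le c_1/8$. The last term is then at most $\sigma_j/4$, so $\sum_{N<i\le j}g_i\ge c\sigma_j-C$.

The lower bound in (5.11) says that $\Lambda_{i-1}\le(1-cg_i)\Lambda_i$. Thus $\Lambda_j\ge\Lambda_N\exp(c\sum_{N<i\le j}g_i)$, which proves (5.14).

By (5.13) and (5.14), the set of times at which $R_j\ge1$ has measure at most $C\varepsilon^{-1}(1+\sigma_j)e^{-c\sigma_j}$. Therefore, by (4.2),

$$
\int_0^tR_j^\gamma\le T+C(1+\sigma_j)^{\gamma/\beta}\min\big\{T,\ \varepsilon^{-1}(1+\sigma_j)e^{-c\sigma_j}\big\}\le T+C(T/\varepsilon)^{1/2}.
$$

This is at most $\tau/2$ for small $T$.

### Step 7. The velocity on a needle: improvement of (H3)

Let $u^{(i)}=\mathcal T(Q\mathbf 1_{B_i})$. Then $u=W+\sum_iu^{(i)}$, with convergence in $W^{2,q}$. Put

$$E_j=\varepsilon^2+\sum_i2^{-|i-j|}m_i .$$

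By (5.12), $\int_0^tE_j\le C\varepsilon$. We claim that on $\mathcal B_j$

$$u=-\Lambda_j\,(0,x_2)+u^{(j)}+w,\qquad Y_j^{-1}|w|+|\nabla w|\le CE_j,\qquad|w_1|\le CE_j|x_1|. \tag{5.15}$$

We use (3.1) and the bound $\int_{B_i}Q\le Cm_iY_i^2$.

*Outer needles, $i<j$.* The boundary condition gives $u^{(i)}(0)=\partial_1u^{(i)}(0)=0$. Symmetry gives $\partial_2u^{(i)}_1(0)=0$. Hence

$$\partial_2u_2^{(i)}(0)=\operatorname{div}u^{(i)}(0)=-m_i.$$

On $\Gamma\cap\{x_2\le Y_i/4\}$ we have $|\nabla^2u^{(i)}|\le Cm_i/Y_i$. By Taylor's formula, the field $\tilde u=u^{(i)}+m_i(0,x_2)$ satisfies

$$Y_j^{-1}|\tilde u|+|\nabla\tilde u|\le Cm_iY_j/Y_i\quad\text{on }\mathcal B_j.$$

*Inner needles, $i>j$.* On $\{|x|\ge Y_j/2\}$ we have $|\nabla u^{(i)}|\le Cm_iY_i/Y_j$. Integrate along the circular arc centred at $0$ that joins $x$ to $\partial\Omega$. This gives $|u^{(i)}|\le Cm_iY_i$ on $\mathcal B_j$.

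The remaining parts of $w$ are $m_j(0,x_2)$ and $W$. They satisfy the required bounds by (H5) and $W(0)=0$. Finally, $w_1$ is odd in $x_1$. This proves (5.15).

On $B_j$ we have $\mathcal K(Q\mathbf 1_{B_i})=-\operatorname{div}u^{(i)}$ for $i\ne j$, and $0\le\mathcal K(Q\mathbf 1_{B_j})\le Cm_j$. The same estimates therefore give $|f-\Lambda_j|\le CE_j$ on $B_j$. By (3.4),

$$|\theta(\rho\circ X)-\theta(\rho_0)-2S_j|\le C\int_0^t(E_j+R_j^\gamma)\le C(\varepsilon+\tau)\le\tfrac12 .$$

### Step 8. The shape of a needle: improvement of (H2)

Fix $j$ and omit it from the notation, except in $B_j$ and $u^{(j)}$. Let

$$n=\min(R,2),\qquad I=Y^{-1}\sup_x\int_{B_j}\frac{dy}{|x-y|}.$$

Since $\beta,\gamma\ge1$, we have $b(R)\le n$ and $R^\gamma\le n\Pi$. So (5.10) gives $Q\le Cn(\Lambda+\Pi)$ on $B_j$.

For $x,y$ in the box, (3.1) and $\Xi(0,y)=-Z(-y)$ give $|\Xi(x,y)|\le C/Y\le C/|x-y|$. Hence, on the box,

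$$|u^{(j)}|\le Cn(\Lambda+\Pi)IY.$$

For $a\in B_j(0)$ set $z(t,a)=X(t,a)/Y(t)$. By (5.15),

$$|\dot z_2|\le CE+C(\Lambda+\Pi)I,\qquad|\dot z_1|\le(\Lambda+CE)|z_1|+Cn(\Lambda+\Pi)I. \tag{5.16}$$

We will use the following consequence of $S'=\Lambda$ and $\int_0^t\Pi\le3$. If $\Psi>0$ and $(\log\Psi)'\ge\frac18$, then

$$\int_0^t\Psi(S)(\Lambda+\Pi)\le C\Psi(S(t)). \tag{5.17}$$

*Vertical position.* For any set $D$ we have $\int_D|x-y|^{-1}dy\le C|D|^{1/2}$. So (5.2) gives $I\le CA^{1/2}$. Then (5.16) and (5.17) imply $|z_2(t)-z_2(0)|\le C\varepsilon^{1/2}$. Thus $\frac34\le z_2\le3$.

*A better bound for $I$.* For two particles of the needle put $d=z_2(t,a)-z_2(t,a')$. By the gradient bound in (5.15) and by (H2),

$$|\dot d|\le CE\,(|d|+A^{1/2})+C(\Lambda+\Pi)A^{1/2}.$$

Gronwall's inequality backward in time gives

$$|d(0)|\le C\big(|d(t)|+A(S(t))^{1/2}\big).$$

Consider the part of $B_j(t)$ in a disc of radius $\ell Y$, where $\ell\ge A^{1/2}$. By the last inequality, it comes from a horizontal slice of $B_j(0)$ of relative height at most $C\ell$. By (5.2), its area is at most $C\ell AY^2$.

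It follows that the disc of radius $A^{1/2}Y$ about $x$ contributes at most $CA^{3/4}$ to $I$. Each dyadic annulus between the radii $A^{1/2}Y$ and $Y$ contributes at most $CA$, and so does the remaining region. Therefore

$$I\le C\big(A^{3/4}+A\log(1/A)\big)\le CA^{3/4}.$$

*Horizontal position.* Put $\Psi(s)=e^{-s}n(s)A(s)^{3/4}$. By (4.1),

$$
(\log\Psi)'=
\begin{cases}
\frac34-\frac14b(R)\ge\frac12,&R<2,\\[2pt]
-\frac14+\frac34b(R)\ge\frac18,&R>2,
\end{cases}
$$

where we used $b(R)\ge\frac12$ for $R\ge2$. Now (5.16), (5.17) and $\alpha e^S\le A$ give

$$|z_1(t)|\le Ce^{S}\big(\alpha+\Psi(S)\big)\le CA^{3/4}\le\tfrac12A^{1/2}$$

for small $\varepsilon$. This improves (H2).

### Step 9. Closing the argument

Conditions (H1)–(H5) are closed in time. On a compact subinterval of $[0,T^*)$, the quantities $\Lambda_j$, $R_j$ and $D_t\theta(\rho)$ are bounded uniformly in $j$. The ratios $|u(x)|/|x|$ and $|u_1(x)|/|x_1|$ are also bounded, and $W$ is continuous in $C^1$. Hence the improved bounds at $t_1$ imply (H1)–(H5) for a slightly longer time, simultaneously for all $j$. The proposition follows. ∎

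## 6. Proof of the main results

**Proof of Theorem 1.** Fix the parameters of Proposition 7. Then $q=2+h/30$ does not depend on $N$ or $r$. By Lemma 6 and (4.4), assertion 1 holds when $r$ is small.

*The lifespan is finite.* For $t<\min(T,T^*)$, estimates (5.9) and (5.13) give

$$c\varepsilon Nt\le S_N(t)\le1.$$

Choose $N$ so that $(c\varepsilon N)^{-1}<\min(T,\eta)$. Then $T^*\le(c\varepsilon N)^{-1}$. All the estimates of Section 5 therefore hold on $[0,T^*)$, and assertion 3 follows from (5.3) and (5.6). Existence and uniqueness before $T^*$ follow from Proposition 4.

*The density blows up.* By (5.1), $\|\rho(t)\|_\infty\ge c\sup_jR_j(S_j(t))$, and the right side is nondecreasing in $t$. It is enough to show that it is unbounded.

Suppose instead that $R_j\le\bar R$ for all $j$ and all $t<T^*$. Below, $C'$ may depend on $\bar R$ and on all the parameters, but not on $j$ or $t$.

We have $2S_j=\theta(R_j)-\theta(\delta_j)\le\frac32\sigma_j+C'$. So (4.2) gives $A_j\le C'e^{-\sigma_j/4}$, and $\sum_jA_j\le C'$. Also $\Pi_j\le\bar\Pi:=1+2\bar R^\gamma$. With $\Lambda_{-1}=0$, the upper bound in (5.11) gives

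$$(1-CA_j)(\Lambda_j+\bar\Pi)\le\Lambda_{j-1}+\bar\Pi .$$

Here $CA_j\le\frac12$, because $\varepsilon$ is small. Multiplying these inequalities gives $\sup_j\Lambda_j\le C'$. By (5.10),

$$\|f\|_{L^\infty(B)}+\|Q\|_\infty\le C'.$$

Now differentiate $Q=(1-b)P+2bf$, recalling that $\nabla Q=0$ almost everywhere outside $B$. By (3.3), (5.4) and (5.8),

$$\|Q\|_{W^{1,q}}\le C'(1+\|\nabla\rho\|_q)+2\|\nabla\mathcal KQ\|_{L^q(B)}\le C'(1+\|\nabla\rho\|_q)+\tfrac12\|Q\|_{W^{1,q}}.$$

Consequently,

$$\|Q\|_{W^{1,q}}+\|u\|_{W^{2,q}}\le C'(1+\|\nabla\rho\|_q).$$

Next we bound $\nabla u$, using

$$u=W+Z*Q+\int\Xi(\cdot,y)Q(y)\,dy.$$

The extension of $Q$ by zero belongs to $C^{1-2/q}(\mathbb R^2)$. The usual logarithmic estimate for Calderón–Zygmund operators bounds $\|\nabla(Z*Q)\|_\infty$ by $C'\log(e+\|Q\|_{W^{1,q}})$. By (3.1) and $Q(t,0)=0$, the gradient of the last term is at most

$$C'\int_\Gamma|y|^{-2}\min\big\{1,\ \|Q\|_{W^{1,q}}|y|^{1-2/q}\big\}\,dy\le C'\log(e+\|Q\|_{W^{1,q}}).$$

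Thus $\|\nabla u\|_\infty\le C'\log(e+\|\nabla\rho\|_q)$. The differentiated continuity equation gives

$$
\frac d{dt}\|\nabla\rho\|_q\le C\|\nabla u\|_\infty\|\nabla\rho\|_q+\|\rho\|_\infty\|\nabla\operatorname{div}u\|_q\le C'(e+\|\nabla\rho\|_q)\log(e+\|\nabla\rho\|_q).
$$

So $\|\rho\|_{W^{1,q}}$ stays bounded up to $T^*$. By (5.7), so does $\|v\|_{H^1}$. This contradicts Proposition 4(b). Hence $\|\rho(t)\|_\infty\to\infty$ as $t\uparrow T^*$. ∎

**Proof of Corollary 2.** Approximate $\rho_0$ in $W^{1,q}$ by smooth, strictly positive densities $\rho_0^n\le2$ of the same mass. Define $u_0^n\in H_0^1$ by (1.2). These velocities are smooth and bounded in $W^{2,q}$. By Proposition 4(c), for each $t<T^*$ the corresponding solutions exist on $[0,t]$ for large $n$, and $\|\rho^n(t)\|_\infty\to\|\rho(t)\|_\infty$. Theorem 1 and a diagonal choice of $t_n\uparrow T^*$ finish the proof. ∎
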